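\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Expl}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\rho}{\varrho}

\title{Rank Rigidity for Injective Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a proper injective metric space whose straight geodesics can be extended, for instance any injective topological manifold, is a locally finite complex of $l_\infty$-polytopes. We then prove rank rigidity for these spaces, assuming pure dimension. If a group acts geometrically, then the space is an $l_\infty$-product in which each factor is a Euclidean building, or has a Morse isometry, or has one after division by a one-parameter group of translations.
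\end{abstract}

\maketitle

\section{Introduction}

A metric space $X$ is \textit{injective} if every $1$-Lipschitz map from a subset of a metric space $B$ to $X$ has a $1$-Lipschitz extension to $B$. By Nachbin \cite{Nac}, the only $n$-dimensional normed example is $l_\infty^n$. The injective hull $\E(S)$ of a finite metric space $S$ is a finite complex of $l_\infty$-polytopes \cite{Isb,Dre}, and Lang \cite{Lan} showed that every hyperbolic group acts \textit{geometrically} (properly and cocompactly, by isometries) on an injective complex with such cells. Pav\'on \cite{Pav} characterized the injective convex polyhedra by their tangent cones. The present work uses tangent cones to determine the global structure of injective spaces without boundary.

Following Descombes and Lang \cite{DesL}, we call a curve $\gamma$ \textit{straight} if $d(z,\gamma(\cdot))$ is convex for every $z\in X$. Straight curves are geodesics of constant speed. We call $X$ \textit{geodesically complete} if every straight segment extends to a straight line. Our first result shows that this condition forces a polyhedral structure. All spaces are assumed to have more than one point.

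\begin{Thm}\label{Thm:poly}
Let $X$ be a proper injective metric space.
\begin{enumerate}[$(i)$]
\item If $X\setminus\{x\}$ is non-contractible for every $x\in X$, for instance if $X$ is a topological manifold, then $X$ is geodesically complete.
\item If $X$ is geodesically complete, then every ball of $X$ lies in an isometric copy of $\E(S)$ for some finite set $S\subset X$. In particular, $X$ is a locally finite complex of $l_\infty$-polytopes.
\end{enumerate}
\end{Thm}

We say that $X$ has \textit{pure dimension} if all its non-empty open subsets have the same dimension. An isometry $g$ is \textit{Morse} if an orbit map $k\mapsto g^ko$ is a quasi-isometric embedding of $\mathbb{Z}$ and, for every $K$, the $(K,K)$-quasi-geodesics with endpoints on this orbit stay uniformly close to it. Our main result is the following.

\begin{Thm}\label{Thm:main}
Let $X$ be a proper, geodesically complete, injective metric space of pure dimension on which a group $\Gamma$ acts geometrically. Then $X$ is an $l_\infty$-product $X_1\times\dots\times X_q$ whose factors are preserved by a finite index subgroup $\Gamma_0$, and each $X_i$ satisfies one of the following:
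\begin{enumerate}[$(i)$]
\item With the Euclidean metric on its cells, $X_i$ is a Euclidean building.
\item Some element of $\Gamma_0$ acts on $X_i$ as a Morse isometry.
\item There is an isometric flow $\Phi$ on $X_i$ commuting with $\Gamma_0$, with $d(x,\Phi_sx)=|s|$ for all $x$ and $s$, and some element of $\Gamma_0$ acts on $X_i/\Phi$ as a Morse isometry.
\end{enumerate}
\end{Thm}

Buildings are meant in the metric sense of \cite{ChaL}, so they include trees and Euclidean spaces. Every injective manifold with a geometric action satisfies the hypotheses. We do not know whether the assumption of pure dimension can be removed.

\begin{Cor}\label{Cor:acyl}
Let $X$ and $\Gamma$ be as in Theorem \ref{Thm:main}. If $X$ is neither a non-trivial $l_\infty$-product nor a building, then $\Gamma$ is acylindrically hyperbolic or has a finite index subgroup with infinite centre.
\end{Cor}

Rank rigidity goes back to Ballmann and Burns--Spatzier for Hadamard manifolds (cf.\ \cite{Bal}). It was proved for $\mathrm{CAT}(0)$ polyhedra of dimension two and three by Ballmann and Brin \cite{BalB1,BalB2} and for $\mathrm{CAT}(0)$ cube complexes by Caprace and Sageev \cite{CapS}. A proof for all proper geodesically complete $\mathrm{CAT}(0)$ spaces with a geometric action has just appeared in \cite{Had}. Injective spaces include cube complexes and many classical buildings \cite{Hae}. Their Morse geodesics were studied by Sisto and Zalloum \cite{SisZ}, and a weak form of rank rigidity is the subject of \cite{DruSZ}, but we know of no earlier structure theorem for injective spaces without Morse geodesics. Theorem \ref{Thm:poly} has a counterpart for median algebras, due to Bestvina, Bromberg and Sageev \cite{BesBS}, and is related to Blufstein's description of a finite Helly complex as the hull of its boundary \cite{Blu}.

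Two examples indicate the difficulties. The first shows that passing to the Euclidean metric does not lead into the setting of \cite{Had}.

\begin{Expl}\label{Expl:prism}
Let $A$ be the non-incidence graph between the vertices and the facets of a triangular prism. The injective cone $\T(A)$ of Section \ref{sec:cones} is homeomorphic to $\R^4$. With the Euclidean metric, it is the product of a line and the cone over the barycentric subdivision of the boundary of the prism, made of spherical triangles with angles $\pi/3,\pi/2,\pi/3$. The equator through the three square facets is a closed geodesic of length $6\arccos(1/\sqrt3)<2\pi$. So this metric is not locally $\mathrm{CAT}(0)$.
\end{Expl}

The second shows that a singularity can change the direction of geodesics irreversibly.

\begin{Expl}\label{Expl:ray}
Glue two copies of $l_\infty^2$ along the ray $\{x_1\le0,\ x_2=0\}$. The result is injective and geodesically complete, and $x_1$ is convex along straight lines. The first coordinate of the velocity can jump from $-1$ to $1$ at the origin, but it can never decrease.
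\end{Expl}

The core of the proof is that a geometric action excludes such a drift: an invariant function of the velocity which never increases along straight lines is constant along them (Proposition \ref{Prop:rec}). We prove this one stratum at a time, by combining the divergence theorem with a local inequality, which in codimension two comes from the de Bruijn--Erd\H{o}s theorem. The reflections that preserve all these functions then define the factors $X_i$.

\section{Finite Hulls and Tangent Cones}\label{sec:cones}

We write $d_z:=d(z,\cdot)$. For a finite metric space $S$,
\[
\E(S)=\bigl\{\varphi\in\R^S:\varphi(s)=\max_{t\in S}(d(s,t)-\varphi(t))\text{ for all }s\bigr\}
\]
is injective for the $l_\infty$-metric. Its open cells are obtained by prescribing the pairs with $\varphi(s)+\varphi(t)=d(s,t)$. If $S$ lies in an injective space $X$, then $\E(S)$ embeds isometrically in $X$ in such a way that its coordinates are the functions $d_s$ (cf.\ \cite{Lan}).

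We use two results of \cite{DesL}. In a proper injective space one can select straight segments depending continuously on their endpoints (Theorem 1.1 there). In a subset of $\E(S)$, the distance between two straight curves is a convex function of time, so straight segments are unique (Proposition 4.3 there).

\begin{proof}[Proof of Theorem~\ref{Thm:poly}]
Consider the following property:
\begin{enumerate}
\item[(E)] for all $p\ne x$, some straight segment starting at $p$ has $x$ as an interior point.
\end{enumerate}
Geodesic completeness implies (E). So does the hypothesis of $(i)$, since otherwise the selected segments would contract $X\setminus\{x\}$ to $p$.

Assume (E), so that $X$ is unbounded. Given a ball $B(o,r)$, let $S$ be a finite $1$-dense subset of the sphere of radius $r+2$ about $o$. Let $\rho\colon X\to\E(S)\subset X$ be a $1$-Lipschitz retraction, and suppose that $p:=\rho(x)\ne x$ for some $x\in B(o,r)$. The compact set
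\[
Z:=\{y\in B(o,r+2):d_s(y)\ge d_s(x)\text{ for all }s\in S\}
\]
misses the sphere, because $d_s(x)\ge2$. Let $y\in Z$ be farthest from $p$. We have $d_s(p)\le d_s(x)\le d_s(y)$ for all $s$. By convexity, no $d_s$ decreases beyond $y$ on a straight segment from $p$ through $y$. This contradicts the choice of $y$. Hence $B(o,r)\subset\E(S)$.

It follows that straight segments are unique. By (E), each of them can be prolonged. Since limits of straight curves are straight, $X$ is geodesically complete.
\end{proof}

From now on, $X$ is proper, injective and geodesically complete. All graphs are finite and have neither loops nor isolated vertices. For a graph $A$ with vertex set $V$ and adjacency relation $\sim$, put
\[
\T(A):=\bigl\{v\in\R^V:v(a)=\max_{b\sim a}(-v(b))\text{ for all }a\bigr\},
\]
with the $l_\infty$-metric. We also regard vertices as coordinate functions. An edge $ab$ is \textit{tight} for $v$ if $v(a)+v(b)=0$, and the tight edges form a graph $A_v$ on $V$. Since every vertex lies on a tight edge,
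\begin{equation}\label{eq:dist}
\|v-w\|=\max_a\,(v(a)-w(a))\qquad\text{for }v,w\in\T(A).
\end{equation}

Let $N(Z)$ be the set of neighbours of $Z\subset V$, put $Z^\perp:=V\setminus N(Z)$, and write $a\perp b$ if $a\not\sim b$. If $Z$ is independent, then so is $\gen{Z}:=\{a:N(a)\subset N(Z)\}$. Sets of this form, including $\emptyset$, are called \textit{subspaces}. A maximal subspace $U$ satisfies $U=U^\perp$.

For a subspace $U$, let $e_U\in\T(A)$ be $-1$ on $U$, $1$ on $N(U)$ and $0$ elsewhere. If $v\in\T(A)$ and $\lambda\ge0$, then $\{v<-\lambda\}$ is a subspace whose set of neighbours is $\{v>\lambda\}$. Therefore $\T(A)$ is the union of the following \textit{chambers}. The chamber $\sigma$ of a maximal chain of subspaces $\emptyset=U_0\subset\dots\subset U_n$ consists of the vectors with
\[
v=-t_j\text{ on }U_j\setminus U_{j-1},\quad v=t_j\text{ on }N(U_j)\setminus N(U_{j-1}),\quad t_1\ge\dots\ge t_n\ge0.
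\]
The $t_j$ identify $\spn\sigma$ with $l_\infty^n$. Every vertex restricts to some $\pm t_j$, and the relative interior of $\sigma$ is open in $\T(A)$.

By \eqref{eq:dist},
\begin{equation}\label{eq:coord}
\|v-Ke_{\gen a}\|=K+v(a)\qquad\text{if }\|v\|\le K/2.
\end{equation}
So a curve in $\T(A)$ is straight if and only if its coordinates are convex. In particular, a straight curve can arrive at $0$ from $u$ and leave towards $w$, with velocities $-u$ and $w$, if and only if $u+w\ge0$. We then call $u$ and $w$ \textit{opposite}. In this case the subspaces $U=\{u<-\lambda\}$ and $W=\{w<-\lambda\}$ are \textit{opposite} as well, meaning that $U\subset N(W)$ and $W\subset N(U)$.

Let $S$ be as in the above proof and let $d(o,y)<r$. Join $s,t\in S$ if $d(s,y)+d(y,t)=d(s,t)$. For this graph $A$, the functions $d_s-d_s(y)$ map a neighbourhood of $y$ isometrically onto a neighbourhood of $0$ in $\T(A)$. This cone is the \textit{tangent cone} $\T_y$. It is injective by \cite[Lemma~3.1]{Pav}, as a closed increasing union of injective balls. It inherits (E), so it is geodesically complete. By \eqref{eq:coord} and the formula $d_z=\max_s(d_s-d_s(z))$ on $\E(S)$, straightness is a local property in $X$. Straight curves are piecewise linear, and we denote their forward velocity by $\gamma^+(t)\in\T_{\gamma(t)}$. The tangent cone of $\T(A)$ at $v$ is $\T(A_v)$.

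A graph is \textit{reduced} if $N(a)\subset N(b)$ implies $a=b$, that is, if singletons are subspaces.

\begin{Lem}\label{Lem:red}
Let $\T(A)$ be injective and geodesically complete. Let $A'$ be the subgraph induced on one vertex for each inclusion-minimal set $N(a)$. Then $A'$ is reduced, and restriction is an isometry $\T(A)\to\T(A')$. For every edge $ab$ of $A$ there is an edge $a'b'$ of $A'$ with $a'\in\gen a$ and $b'\in\gen b$.
\end{Lem}

\begin{proof}
Note that $N(b)\subset N(a)$ if and only if $b\le a$ as functions on $\T(A)$. Suppose that this holds with $b\ne a$. Let $v\in\T(A)$, and let $K$ be the set of vertices whose only tight edge leads to $a$. For small $\eps>0$ we have $p:=v-\eps1_K+\eps1_a\in\T(A)$, provided that $K\neq\emptyset$. On a straight ray from $p$ through $v$, all coordinates other than $a$ are then bounded below, and so is $a\ge b$. The ray would be bounded. Hence $K=\emptyset$, and restriction maps $\T(A)$ to $\T(A-a)$. The formula for $v(a)$ gives a $1$-Lipschitz inverse. Repeating this proves the first two assertions.

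Computing \eqref{eq:coord} in $\T(A')$ shows that $a$ is the maximum of the vertices of $A'$ in $\gen a$. Evaluating at $e_{\gen b}$, we find one of them, $a'$, adjacent to $b$. Now argue in the same way for the edge $ba'$.
\end{proof}

We write $A(y)$ for the reduced graph of $\T_y$. It is intrinsic: its vertices are the minimal germs at $y$ of the functions $d_z-d_z(y)$ with $z\ne y$, and two are adjacent if their sum is non-negative. For $x$ near $y$, the vertices of $A(x)$ come from vertices of $A(y)$. We record two cases, for a reduced graph $A$:
\begin{enumerate}[$(a)$]
\item At $x=e_U$, the elements of $U$ keep all their neighbours in $A_x$ and are distinct vertices of $A(x)$.
\item At $x=e_c$, a vertex $a\in c^\perp\setminus\{c\}$ has the neighbours $N(a)\setminus N(c)$ in $A_x$. It generates the subspace $\gen{a,c}\setminus\{c\}$ of $A_x$.
\end{enumerate}

The cone $\T_y$ is the $l_\infty$-product of the cones $\T(C)$, where $C$ runs over the components of $A(y)$. A \textit{sector} at $y$ is a product of chambers of these factors. If $C$ is bipartite with sides $V_\pm$, put $\delta:=1_{V_+}-1_{V_-}$ and $L_C:=\R\delta$. Otherwise let $V_+=V_-$ be the whole vertex set of $C$ and put $L_C:=0$. In both cases $\T(C)+L_C=\T(C)$, and we set
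\[
\mu(v)=(\mu_+(v),\mu_-(v)):=\Bigl(\max_{V_+}v,\ \max_{V_-}v\Bigr).
\]
Since $\mu_\pm=-\min_{V_\mp}$ on $\T(C)$ and on its tangent cones, opposite vectors satisfy $\mu_\pm(u)=\mu_\mp(w)$, and $\mu(\gamma^+)$ is constant along straight curves.

From now on $X$ has pure dimension, and so do all the cones above. Put $\Lambda_y:=\prod_CL_C$. The \textit{codimension} of $y$ is $\dim X-\dim\Lambda_y$, and that of $C$ is $\dim\T(C)-\dim L_C$. Points near $y$ and outside $\Lambda_y$ have smaller codimension. So the points of codimension $m$ form a flat manifold $X^{(m)}$ with tangent spaces $\Lambda_y$. Points of $X^{(0)}$ are called \textit{regular}.

A component of codimension $0$ is an edge. One of codimension $1$ is a complete graph $K_q$, or $K_{q,q}$ minus a perfect matching, with $q\ge3$. Thus at $y\in X^{(1)}$ the cone is a union of $q\ge3$ half-spaces $\Lambda_y+[0,\infty)p_i$ with $\mu(p_i)=(1,1)$. A straight curve arriving with velocity $\lambda-sp_i$, where $\lambda\in\Lambda_y$ and $s>0$, can leave with exactly the velocities $\lambda+sp_j$, $j\ne i$.

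\section{Polar Graphs}

The following condition is a form of the Buekenhout--Shult axiom \cite{BueS}.

\begin{Def}
A reduced graph is \textit{polar} if no set $N(a)$ contains a subspace with more than one element.
\end{Def}

A graph is polar if and only if its components are. A non-polar component has codimension at least two.

\begin{Lem}\label{Lem:polar}
Let $A$ be polar, and let $\T(A)$ be injective, geodesically complete and of pure dimension $n$. Then opposite subspaces have the same rank, and the chains of non-empty subspaces form a spherical building of type $C_n$, not necessarily thick.
\end{Lem}

\begin{proof}
By purity the subspaces form a graded poset, with rank function $\rk$. For a subspace $U$ and a vertex $a$, we claim that the subspace $H:=U\cap a^\perp$ has corank at most one in $U$.

Suppose that $H\subsetneq U'\subsetneq U$ for a subspace $U'$. Pick $c\in U'\setminus H$, $b\in U\setminus U'$ and $b'\in N(b)\setminus N(U')$. By Lemma \ref{Lem:red} and $(b)$, we can replace $b$ by a vertex of $A(e_c)$ which lies in $U$ and is adjacent to $b'$. By minimality, all elements of $\gen{b,c}\setminus\{c\}$ are then adjacent to $b'$, so they lie outside $U'$. Thus $\gen{b,c}\subset U\setminus H\subset N(a)$, a contradiction.

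If $W$ is opposite to $U=\gen Z$, then $W\cap Z^\perp=\emptyset$, so $\rk W\le|Z|$ by the claim. Every subspace $U$ has an opposite and is generated by $\rk U$ vertices. Hence opposite subspaces have equal rank, and $\rk\gen Z\le|Z|$. In particular, adjoining a vertex raises the rank by at most one.

The lattice of subspaces of $U$ is therefore atomistic and upper semimodular. Its coatoms have the form $U\cap a^\perp$, so it is lower semimodular by the claim. It is thus a projective space, possibly with lines of two points.

Subspaces are closed under intersection. If $M$ is maximal and $a\notin M$, then $\gen{a,M\cap a^\perp}$ is the unique maximal subspace containing $a$ and meeting $M$ in corank one. Opposite maximal subspaces are disjoint. These are the axioms of a polar space \cite[7.1]{Tit}, and its flag complex is a building by \cite[7.4]{Tit}.
\end{proof}

\section{Monotone Functions and Colours}

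Let $\T X$ be the disjoint union of the tangent cones. We write its elements as $(x,v)$, or as $v$ when the base point is clear.

\begin{Def}
A function $f\colon\T X\to\R$ is \textit{monotone} if it is $1$-Lipschitz on every $\T_x$ and $f(\gamma^+(t))$ is non-increasing for every straight curve $\gamma$. It is \textit{parallel} on an open set $O$ if, in addition, $f(\gamma^+(t))$ is constant for straight curves in $O$, and $f(x,v)$ is locally independent of $x$ on the regular part of $O$.
\end{Def}

If $f$ is parallel on the regular set, then each sector $\sigma$ at $y$ determines a function $f_\sigma$ on $\spn\sigma$, and $f(y,w)\ge f_\sigma(w)$ for $w\in\sigma$. If $f$ is also parallel near $x\in\sigma$, then
\begin{equation}\label{eq:fsigma}
f(x,v)=f_\sigma(v)\qquad\text{whenever }x+\eps v\in\sigma\text{ for small }\eps>0.
\end{equation}
Both statements are clear for vectors pointing into the interior, and follow in general by continuity.

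The next proof uses the Liouville measure as in \cite{BalB1}.

\begin{Lem}\label{Lem:base}
A monotone function $f$ which is invariant under a geometric action is parallel on $X^{(0)}\cup X^{(1)}$.
\end{Lem}

\begin{proof}
Slow geodesics show that $f(\cdot,0)$ is constant, so $f$ is bounded on vectors of bounded norm. In a convex regular chart, the segment from $x$ to $x'$ gives
\begin{equation}\label{eq:cone}
f(x',v)\le f(x,v)+2\|v-(x'-x)/s\|\qquad\text{for all }s>0.
\end{equation}
So $f(\cdot,v)$ is continuous outside a countable subset of each line with direction $v$. In particular it is measurable.

Fix an orbit of the signed permutation group in $l_\infty^n$, where $n=\dim X$. Let $\mathcal V$ be the set of vectors at regular points which lie in this orbit, with the invariant measure induced by volume. For almost every vector in $\mathcal V$, all straight rays starting with it avoid the points of codimension at least two.

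At each point of $X^{(1)}$, choose one of the $q-1$ continuations with equal probability. Transport along a trajectory is a local isometry, and a trajectory has the same probability as its reverse. So this random flow preserves the measure, which is finite modulo the group. As $f$ does not increase along trajectories and its integral is preserved, almost every vector is \textit{good}: $f$ is constant along all rays starting with it.

Let $x,x'$ be close in a regular chart, and let $(x_1-sv,v)$ be good with $s$ small. Then $f(x_1-sv,v)=f(x_1+sv,v)$. Applying \eqref{eq:cone} twice and letting $x_1\to x$ gives $f(x',v)\le f(x,v)+2\|x-x'\|/s$. So $f(\cdot,v)$ is locally Lipschitz.

Now let $(x,v)$ be good, and follow a trajectory up to a time $R$ at which it is regular. Nearby trajectories can be unfolded together with it into $l_\infty^n$. For $x'$ close to $x$, the velocity $v+(x-x')/R$ therefore leads from $x'$ to the same endpoint, and
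\[
f(x',v)\ge f(x,v)-2\|x-x'\|/R .
\]
Since $R$ can be arbitrarily large, the derivative of $f(\cdot,v)$ vanishes almost everywhere. Thus $f(\cdot,v)$ is locally constant. Finally, every way of crossing $X^{(1)}$ is realized by a nearby parallel good trajectory, so $f$ is constant along these crossings. Velocities tangent to $X^{(1)}$ are covered by continuity.
\end{proof}

Let $\F$ be a family of functions which are parallel near $y$. We call $\F$ \textit{tame} at $y$ if, for every non-polar component $C$ of $A(y)$ and every $f\in\F$, the value $f_{\sigma_C\times\sigma'}(v_C,v')$ depends on the pair $(\sigma_C,v_C)$ only through $\mu(v_C)$.

For a sector $\sigma$, let $W_\sigma$ be the group generated by those isometric linear reflections of $\spn\sigma=l_\infty^n$ which preserve $f_\sigma$ for all $f\in\F$. Its orbits on the $2n$ signed coordinate functions are the \textit{colours}. A colour $\kappa$ has an opposite $-\kappa$, possibly equal to $\kappa$. The coordinates occurring in $\pm\kappa$ form a \textit{block}. Put
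\[
m_\kappa(v):=\max_{h\in\kappa}h(v).
\]
The colour and its block are \textit{soft} if the block has more than $|\{\kappa,-\kappa\}|$ coordinates and all $f_\sigma$ depend on these only through $m_\kappa$ and $m_{-\kappa}$. A vertex of $A(y)$ receives the colour of its restriction to $\sigma$.

\begin{Lem}\label{Lem:colour}
Let $\F$ be tame at $y$.
\begin{enumerate}[$(i)$]
\item For any two sectors at $y$, there is a linear isometry between their spans which preserves all $f\in\F$ and the colour of every vertex.
\item Adjacent vertices have opposite colours.
\item The vertices of a non-polar component have soft colours.
\end{enumerate}
\end{Lem}

\begin{proof}
For $(i)$, we change the chamber in one component $C$ at a time. If $C$ is not polar, then tameness shows that all vertices of $V_+$ have one colour and those of $V_-$ have the opposite one. The two chambers have the same dimension, and any linear isometry preserving $\mu$ will do.

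If $C$ is polar, then by Lemma \ref{Lem:polar} we may assume that the chains differ only in their $j$-th terms $Z$ and $Z'$. Let $r$ exchange $t_j$ and $t_{j+1}$, or change the sign of $t_j$ if $j$ is the last index. Take a segment with velocity $t$ arriving at the common wall, and continue it with velocity $rt$ in the other chamber. Every vertex $a$ is linear along this curve, with two kinds of exceptions:
\begin{itemize}
\item $j$ is not last, and $a\in U_{j+1}\setminus(Z\cup Z')$ or $a\in N(Z)\cap N(Z')\cap U_{j-1}^\perp$;
\item $j$ is last and $a\in U_{j-1}^\perp\setminus(Z\cup Z')$.
\end{itemize}
An exceptional vertex equals $-t_{j+1}$ on both chambers or $t_j$ on both, so it is convex along the curve. The curve is therefore straight, and the isometry $t\mapsto rt$ between the spans preserves $\F$. It preserves the non-exceptional vertices, and it preserves the others up to $r$.

If there is an exceptional vertex $a$, then $\gen{U_{j-1},a}$ or $U_{j+1}\cap a^\perp$ gives a third chamber at the wall. Passing through all three shows that $r\in W_\sigma$. This proves $(i)$.

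For $(ii)$, note that if $a\sim b$, then $b=-a$ on a chamber whose chain starts with $\{a\}$.

For $(iii)$, let $\kappa$ be the colour of $V_+$. For a choice of signs of the coordinates in its block which is compatible with $V_+$, the reflection group $W_\sigma$ contains all their permutations. If $\kappa=-\kappa$, it also contains all even sign changes.

If $C$ is not bipartite, it has at least two coordinates. By tameness, every coordinate of the block except one of largest modulus can then be replaced by $0$ without changing any $f_\sigma$. If $C$ is bipartite, it has at least three coordinates, and any coordinate lying between two others can be moved freely between them. This settles the case $\kappa\ne-\kappa$.

In the remaining case, let $x_1$ have the largest modulus in the block and let $x_2,x_3$ be two other coordinates, with $|x_2|\ge|x_3|$. Arrange that $x_1\ge0\ge x_2$ and move $x_3$ to $0$. Then change the signs of $x_2,x_3$ and move $x_2$ to $0$.
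\end{proof}

Thus the colours at $y$ do not depend on the sector. Suppose that $\F$ is parallel and tame on an open set. For $x$ near $y$, a common regular point identifies the colours at $x$ with those at $y$. This does not depend on the regular point, since the vertices of $A(x)$ come from $A(y)$. So the colours form a local system, and softness is locally constant. By $(ii)$, each $m_\kappa$ is a maximum of functions $\mu_\pm$ of components, so it is locally a parallel function.

The \textit{speeds} of a vector $v$ are the numbers $|m_\kappa(v)|$ for the soft colours, together with the moduli of its coordinates in the non-soft blocks. The latter involve only polar components, where opposite subspaces have equal rank. Hence the speeds, listed in decreasing order, are parallel functions.

\section{The Link of a Stratum}\label{sec:link}

In this section $A$ is a connected reduced graph such that $\T:=\T(A)$ is injective, geodesically complete and of pure dimension $n$. We put $L:=L_A$ and $l:=\dim L$, and assume that $m:=n-l\ge2$. Let
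\[
Y:=\T\setminus L,\quad\Sigma:=\{w\in\T:\mu(w)=(1,1)\},\quad\Omega:=\{(u,w)\in\Sigma^2:u+w\ge0\}.
\]
Every point of $Y$ is uniquely of the form $\lambda+sw$ with $\lambda\in L$, $s>0$ and $w\in\Sigma$. Its opposites are the points $-\lambda+su$ with $(u,w)\in\Omega$.

For a parallel function $g$ on $Y$, the outgoing and incoming values are
\[
\alpha(w):=g(w,w),\qquad\beta(u):=g(u,-u)\qquad(u,w\in\Sigma).
\]
Let $\nu(p)$ be the number of components of a small punctured neighbourhood of $p$ in $\Sigma$. Put $\omega:=\nu-2$ if $m=2$, and $\omega:=\nu-1$ if $m\ge3$. This weight vanishes except at the finitely many points of codimension $m-1$. Define
\[
I(g):=\sum_{p\in\Sigma}\omega(p)\bigl(\alpha(p)-\beta(p)\bigr).
\]

\begin{Prop}\label{Prop:local}
Let $\G\supset\{\mu_+,\mu_-\}$ be a family which is parallel and tame on $Y$. Assume that $\alpha(w)\le\beta(u)$ for all $g\in\G$ and $(u,w)\in\Omega$. Then:
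\begin{enumerate}[$(i)$]
\item $I(g)\ge0$ for all $g\in\G$, and $I(g)=0$ implies $\alpha(w)=\beta(u)$ on $\Omega$.
\item If $I(g)=0$ and $A$ is not polar, then $\alpha$ is constant.
\end{enumerate}
\end{Prop}

The proof is organized by the number of speeds. If there are many, they prevent $\Omega$ from having interior points, and this forces $A$ to be polar. If there are as few as possible, $\alpha$ is constant. Only one case lies in between, and there we compute $I(g)$.

\begin{Lem}\label{Lem:bd}
Let $u,w\in\Sigma$, and let $g$ be any parallel function on $Y$.
\begin{enumerate}[$(i)$]
\item If $(u,w)\notin\Omega$, then the straight segment from $u$ to $w$ lies in $Y$.
\item If $(u,w)\in\partial\Omega$, then $\alpha(w)=\beta(u)$.
\item On each component of $\Sigma$, the functions $\alpha$ and $\beta$ have the same range.
\end{enumerate}
\end{Lem}

\begin{proof}
If the segment meets $L$ at $\lambda$, then positive multiples of $u-\lambda$ and $w-\lambda$ are opposite. Comparing $\mu$ gives $\lambda=0$ and $(u,w)\in\Omega$. This is $(i)$.

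In $(ii)$, the segment from $u$ through $0$ to $w$, parametrized on $[-1,1]$, is a limit of straight segments in $Y$. Their coordinates are convex, so their velocities at the times $-1/2$ and $1/2$ tend to $-u$ and $w$. Pass to a subsequence with fixed chambers at these times and use \eqref{eq:fsigma}.

Similarly, if $\gamma$ is a straight ray, then $\gamma^+(t)$ and $\gamma(t)/t$ have the same limit $w$. If $g$ is parallel near $\gamma$ and $w\in\Sigma$, then
\begin{equation}\label{eq:ray}
g(\gamma^+)=\alpha(w).
\end{equation}
For $(iii)$, let $w\in\Sigma$ and pick $x\notin L+\R w$ in the interior of a chamber containing $w$. Extend the ray $x+tw$ to a straight line. Straight rays starting in $L$ are linear, so this line lies in $Y$. Its backward limit direction $u$ is opposite to $w$ and lies in the same component of $\Sigma$. The argument for \eqref{eq:ray}, applied at both ends and in both orientations, gives $\alpha(w)=\beta(u)$ and $\beta(w)=\alpha(u)$.
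\end{proof}

In the next three lemmas $\Sigma$ is assumed to be connected. Colours and speeds refer to $\G$. Let $k$ be the number of speeds, and put
\[
e:=k-l-1.
\]
If $l=1$, every colour lies in one side of $A$, because $\mu_\pm\in\G$. By the speeds of a point $w\in Y$ we mean those of the vector $(w,w)$. On a chamber $\sigma$ they are the $t_j$ with $j$ in a set $J_\sigma$ of $k$ indices. Directly from the definition,
\begin{equation}\label{eq:J}
1\in J_\sigma,\quad\text{and }2\in J_\sigma\text{ if }t_1\text{ and }t_2\text{ have different colours.}
\end{equation}
The set $\Sigma$ is the union of the simplices $\sigma\cap\{t_1=\dots=t_{l+1}=1\}$, where for $l=1$ we use only the chambers whose subspace $U_2$ meets both sides. On such a simplex exactly $e\ge0$ speeds are free coordinates.

\begin{Lem}\label{Lem:many}
If $e\ge2$, then $\Omega$ has empty interior.
\end{Lem}

\begin{proof}
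Otherwise some $u\in\Sigma$ with a speed in $(0,1)$ is opposite to all points of a non-empty open set. Let $F\subset\Sigma$ be the set of points with the same speeds as $u$. It has codimension at least two in every maximal simplex and contains no vertex. So $\Sigma\setminus F$ is connected and dense. By Lemma \ref{Lem:bd}$(ii)$, the opposites of $u$ form an open and closed subset of $\Sigma\setminus F$. Hence $u$ is opposite to every point, including itself, which is absurd.
\end{proof}

\begin{Lem}\label{Lem:rigid}
If $e\ge1$ and $\Omega$ has empty interior, then $A$ is polar.
\end{Lem}

\begin{proof}
Apply Lemma \ref{Lem:bd}$(ii)$ to the speeds of $\lambda+sv$, for fixed $\lambda\in L$ and $s>0$. It shows that opposite points of $Y$ have the same speeds. Call a subspace $U$ \textit{proper} if $e_U\in Y$. The colours at $e_U$ and $e_{U'}$ are identified whenever $U\subset U'$ are proper, compatibly along chains. By $(a)$ and Lemma \ref{Lem:colour}, every element of $U$ has a colour at $e_U$, which these identifications preserve.

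\textit{Step 1. If $a\perp b$, then $\gen{a,b}$ is proper.} Otherwise $l=1$ and, say, $\gen{a,b}=V_+$, so that $N(a)\cup N(b)=V_-$. Take a chamber whose chain runs from $\{b\}$ to $V_+$. Each of its points is opposite to $t_1\delta+(t_1-t_n)e_a$. Its speeds thus depend only on $t_1$ and $t_n$, contrary to $k\ge3$.

\textit{Step 2. Let $a\perp c$ be distinct and $U=\gen{a,c}$. If $a$ and $c$ have the same colour at $e_U$, then so do all elements of $U$. Otherwise $U=\{a,c\}$.} Indeed, let $b\in U$. The neighbours of $b$ in $A(e_U)$ all have the same colour, and each is adjacent to $a$ or to $c$. This gives the first assertion. In the second case they are all adjacent to $a$ or all adjacent to $c$, and $A(e_U)$ is reduced.

For $a\perp c$, let $\kappa_c(a)$ be the colour of $a$ at $e_{\gen{a,c}}$, transported to $e_c$. Then
\begin{equation}\label{eq:kappa}
\kappa_c(a')=-\kappa_c(a)\qquad\text{if }a,a'\in c^\perp\text{ and }a\sim a'.
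\end{equation}
Indeed, Lemma \ref{Lem:red} and $(b)$ give an edge of $A(e_c)$ with ends in $\gen{a,c}\setminus\{c\}$ and $\gen{a',c}\setminus\{c\}$. By Step 2, its ends have the colours $\kappa_c(a)$ and $\kappa_c(a')$.

\textit{Step 3. If $a\perp c$ and $\kappa_c(a)\ne\kappa_c(c)$, then $N(a)\subset c^\perp$.} By Step 2, $U=\{a,c\}$ is a subspace. By \eqref{eq:J}, two speeds of $e_U$ equal $1$. A common neighbour $a'$ of $a$ and $c$ would make $e_U$ opposite to $e_{a'}$, which has only one non-zero speed.

\textit{Step 4. There is only one block.} Fix $c$. By Step 3 and \eqref{eq:kappa}, the set of $a\in c^\perp$ with $\kappa_c(a)\ne\pm\kappa_c(c)$ is closed under adjacency. It does not contain $c$, so it is empty. The elements of a proper maximal subspace therefore lie in one block, and they represent all coordinates of a chamber.

\textit{Step 5. The block is not soft.} Otherwise $e\ge1$ forces $l=0$ and two colours $\kappa\ne-\kappa$. Write $a\approx c$ if $a\perp c$ and $\kappa_c(a)=\kappa_c(c)$. This relation is symmetric. If $a\approx c\approx a'$, then $a\perp a'$ by \eqref{eq:kappa}, and comparing colours at $e_{\gen{a,a',c}}$ gives $a\approx a'$.

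For each $a$, the set $a^\perp\setminus\{a\}$ contains an edge, as $n\ge2$. By \eqref{eq:kappa} one of its ends $c$ satisfies $c\not\approx a$. By Step 3 and \eqref{eq:kappa}, every neighbour of $a$ is equivalent to $c$. So the ends of any walk of even length are equivalent, and in particular non-adjacent. Thus $A$ is bipartite, contrary to $l=0$.

It follows that all $t_j$ are speeds. If a subspace $U\ne\emptyset$ lies in $N(a)$, then $e_U$ is opposite to $e_a$ and hence has only one non-zero speed. So $|U|=1$.
\end{proof}

\begin{Lem}\label{Lem:lift}
If $\Omega$ has an interior point and $\alpha(w)=\beta(u)$ on $\Omega$, then $\alpha$ is constant.
\end{Lem}

\begin{proof}
We claim that if $u,w\in\T$ are opposite, then every $w'\in\T$ has an opposite $u'$ with $\|u'-u\|\le\|w'-w\|$. By moving along a geodesic from $w$ to $w'$ and using compactness, it suffices to treat the case where $z:=w'-w$ has sufficiently small norm $\eps$.

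Let $Q:=\{u+w=0\}\subset V$. An edge within $Q$ is tight for $u$ if and only if it is tight for $w$. So the function equal to $z$ on $Q$ and to $\eps$ elsewhere has a non-negative sum on every edge of $A_u$. Lowering its coordinates one at a time gives $z_1\in\T(A_u)$ with $\|z_1\|\le\eps$ and $z_1\le z$ on $Q$. Let $z_2\in\T(A_u)$ be opposite to $z_1$. Then $u':=u+z_2$ proves the claim.

Consider the equivalence relation on $\Sigma$ generated by having a common opposite. The function $\alpha$ is constant on its classes, and some class contains a ball of radius $\eps>0$. By two applications of the claim, if a class contains the $\eps$-ball about $w$, then it contains the $\eps$-ball about every point sharing an opposite with $w$. So this class is open and closed, and equals $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:local}]
If $\Sigma$ is disconnected, then points of different components are opposite by Lemma \ref{Lem:bd}$(i)$. By part $(iii)$ of that lemma, $\alpha$ and $\beta$ are equal to the same constant. This also holds if $\Sigma$ is connected and $e=0$, since there is then a single soft block and $g$ depends only on $\mu$. In these cases we are done.

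Let now $\Sigma$ be connected and $e\ge1$. Then $(ii)$ follows from $(i)$ by Lemmas \ref{Lem:rigid} and \ref{Lem:lift}. We prove $(i)$ in three cases.

\textit{Case 1: $e\ge2$.} Here $m\ge3$. By Lemmas \ref{Lem:many} and \ref{Lem:rigid}, $\Omega=\partial\Omega$ and $A$ is polar. So $\alpha(w)=\beta(u)$ on $\Omega$. The chambers containing a given point are gallery connected, whence $\omega=0$.

\textit{Case 2: $m=2$.} Give the graph $\Sigma$ the Euclidean angular metric about $L$. All points of $Y$ have codimension at most one, so a local geodesic $c$ in $\Sigma$ unfolds to a circle about $L$ in $l_\infty^n$. Straight segments in $Y$ correspond to linear segments missing $L$ in these unfoldings. Hence two points are opposite if and only if their distance is at least $\pi$, and $\Sigma$ has girth at least $2\pi$.

The function $\psi(t):=\alpha(c(t))$ is $2\pi$-periodic and $\beta(c(t))=\psi(t+\pi)$. In particular $\alpha(w)=\beta(u)$ at distance $\pi$. Any subarc of $c$ determines $\psi$, so $\psi$ is independent of $c$ up to translation and reflection.

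If $\Sigma$ is a circle, then $\omega=0$. If its length is $2\pi$, we are done. If it is longer, the hypothesis makes $\psi$ non-increasing, hence constant.

Otherwise $\Sigma$ has branch points, and $\psi$ is symmetric about each of them. They unfold to reflection hyperplanes, so the lengths of the arcs between them are multiples of $\pi/4$ if $l=0$ and of $\pi/3$ if $l=1$. Let $\vartheta=\pi/j$ be the greatest common divisor of $\pi$ and these lengths, and subdivide $\Sigma$ into edges of length $\vartheta$. Then $\psi$ has period $2\vartheta$ and is symmetric about every vertex. If $j$ is even or the subdivided graph has an odd cycle, then $\pi$ is a period and $\alpha=\beta$. Then $I(g)=0$, and equality on $\Omega$ follows from the symmetry of $\Omega$.

So let $j\in\{1,3\}$, and let the graph be bipartite with $n_i$ vertices of type $i\in\{0,1\}$. At distance $\theta\in[0,\vartheta]$ from the vertices of type $0$ we have $\alpha=\psi(\theta)$ and $\beta=\psi(\vartheta-\theta)$. Both types have the same total degree, so
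\begin{equation}\label{eq:I2}
I(g)=2(n_0-n_1)\bigl(\psi(\vartheta)-\psi(0)\bigr).
\end{equation}
Let $(K_i)$ be the statement that two vertices of type $i$ have distance $\pi+\vartheta$. Apply the hypothesis to pairs of points on a geodesic between them. It shows that $\psi$ is non-decreasing on $[0,\vartheta]$ under $(K_0)$, and non-increasing under $(K_1)$.

If $(K_1)$ fails, then $n_0\ge n_1$, with equality only if $(K_0)$ fails too. For $j=1$ this holds because $n_1=1$. For $j=3$, regard the vertices of types $1$ and $0$ as points and lines. Any two points lie on exactly one line, and not all points are collinear. By de Bruijn and Erd\H{o}s \cite{BruE}, there are then at least as many lines as points, with equality only if any two lines meet.

The same holds with the types exchanged. Thus either $\psi$ is constant, or \eqref{eq:I2} is positive, or both $(K_i)$ fail. In the last case $n_0=n_1$ and $\Sigma$ has diameter $\pi$, so $\alpha(w)=\beta(u)$ on $\Omega$.

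\textit{Case 3: $e=1$ and $m\ge3$.} Here $k<n$, so there is a soft colour $\kappa$. Every block is soft or consists of one coordinate. If all colours are self-opposite, then $g$ is even in the velocity. So $\alpha=\beta$ and we conclude as before. Otherwise there are three possibilities, and in each we define a height $h$:
\begin{itemize}
\item $l=0$, $\kappa=-\kappa$, and there is one more coordinate $t$; put $h:=t$;
\item $l=0$, $\kappa\ne-\kappa$, and there is no other block; put $h:=m_\kappa-m_{-\kappa}$;
\item $l=1$, $\kappa\ne-\kappa$, and there is one more coordinate $t$, signed to lie on the side of $\kappa$; put $h:=2t-m_\kappa+m_{-\kappa}$.
\end{itemize}
If the colours have non-trivial monodromy, then $l=0$ and $g$ is again even. So we may assume that $h$ and $r:=m_\kappa+m_{-\kappa}\ge0$ are parallel functions on $Y$. The first is odd and the second is even in the velocity, and $g$ is a function of $(h,r,\mu)$.

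Let $\theta(w)\in[0,\pi]$ be the polar angle of $(h,r)$ at the vector $(w,w)$. On $\Sigma$ this angle determines $(h,r)$. Hence $\alpha=\psi(\theta)$ and $\beta=\psi(\pi-\theta)$ for some function $\psi$. By Lemma \ref{Lem:bd}$(ii)$,
\begin{equation}\label{eq:theta}
\theta(u)+\theta(w)=\pi\qquad\text{on }\partial\Omega.
\end{equation}
The points of $\Sigma$ with $\theta=0$ and $\theta=\pi$ will be called north and south poles. Their numbers $n_0$ and $n_1$ are finite, since $r$ vanishes only on an $(l+1)$-dimensional subspace of the span of each chamber.

By Lemma \ref{Lem:colour}$(ii)$, each $\Lambda_x$ contains a vector which is constant on every colour and has $h=1$. It is unique modulo $L$. Along the flow of this vector field, the value $r(x,x)$ is constant and $h(x,x)$ increases with unit speed. The flow thus identifies the complement of the poles in $\Sigma$ with $\{\theta=\pi/2\}\times(0,\pi)$, and every flow line runs from a south pole to a north pole. In particular, the sum of $\nu$ over the north poles equals its sum over the south poles.

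The weight $\omega$ is supported on the poles. Indeed, if $\omega(p)\ne0$, then $\T_p\setminus\Lambda_p$ is disconnected and $p$ has codimension $m-1\ge2$. So $A(p)$ has a single component of positive codimension, and it is not polar by Lemma \ref{Lem:polar}. It lies in the soft block, and a dimension count shows that it fills this block. Since the radial vector at $p$ lies in $\Lambda_p$, we get $r(p,p)=0$. Therefore
\begin{equation}\label{eq:I3}
I(g)=(n_0-n_1)\bigl(\psi(\pi)-\psi(0)\bigr).
\end{equation}

The function $x\mapsto r(x,x)$ is locally a sum of maxima of coordinates, hence convex along straight curves in $Y$. It would vanish on a straight segment in $Y$ between two poles. As there are only finitely many poles, distinct poles are opposite.

Let $\theta(u)+\theta(w)<\pi$, and move $u$ and $w$ along their flow lines to north poles. By \eqref{eq:theta}, $u$ and $w$ are opposite if and only if these poles are distinct. In particular every north pole is the end of the flow lines passing near it. So $n_0\ge2$ implies that $\psi$ is non-decreasing. Likewise, $n_1\ge2$ implies that $\psi$ is non-increasing. Thus either $\psi$ is constant, or \eqref{eq:I3} is positive, or $n_0=n_1=1$. In the last case \eqref{eq:theta} holds on all of $\Omega$, and so $\alpha(w)=\beta(u)$ there.
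\end{proof}

In Example \ref{Expl:ray} we have $m=2$ and $j=1$. For $g(x,v)=-v_1$ one finds $n_0=2$, $n_1=1$ and $I(g)=4$.

\section{Invariant Monotone Functions Are Parallel}

Let $X$ and $\Gamma$ be as in Theorem \ref{Thm:main}. From now on, $\F$ is the family of all monotone functions on $\T X$ which are invariant under some finite index subgroup of $\Gamma$.

\begin{Prop}\label{Prop:rec}
The family $\F$ is parallel and tame on $X$.
\end{Prop}

\begin{proof}
We use induction on the codimension. Lemma \ref{Lem:base} covers codimension at most one, where all graphs are polar. Let $m\ge2$, assume the statement in codimension less than $m$, and let $y\in X^{(m)}$.

Suppose first that $A(y)$ has several components of positive codimension. Each of them occurs at nearby points of smaller codimension, obtained by moving into open chambers of the other factors. This gives tameness at $y$. It also allows us to replace a vector by the negative of an opposite vector in one factor at a time. Hence $f_\sigma(w)=f_{\sigma'}(-u)$ for opposite $w\in\sigma$ and $u\in\sigma'$. For $u\notin\Lambda_y$, monotonicity gives
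\begin{equation}\label{eq:squeeze}
f_\sigma(w)\le f(y,w)\le f_{\sigma'}(-u),
\end{equation}
so equality holds. By continuity it holds for all $u$. The same applies to the points of $X^{(m)}$ near $y$, so $f$ is parallel near $y$.

Now suppose that $A(y)$ has only one component $A$ of positive codimension. For $f\in\F$, $\lambda\in\Lambda_y$ and $s>0$, put
\[
g_{\lambda,s}(x,v):=s^{-1}f(x,\lambda+sv),
\]
where $x\in\T(A)\setminus L_A$ is close to $0$, and extend this by scaling $x$. By \eqref{eq:fsigma}, translating $x$ along $\Lambda_y$ does not change these values. Together with $\mu_\pm$, these functions therefore satisfy the hypotheses of Proposition \ref{Prop:local}. So $I(g_{\lambda,s})\ge0$. We shall show that equality holds.

Fix $f$, invariant under a finite index subgroup $\Gamma'$, and fix $R>0$. For $x\in X^{(m-1)}$, define $\omega(x)$ as in Section \ref{sec:link}, with $\nu(x)$ the number of components of $\T_x\setminus\Lambda_x$. Using Hausdorff measures, set
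\[
F(x):=\omega(x)\int_{v\in\Lambda_x,\ \|v\|\le R}f(x,v)\,v\,dv .
\]
This vector field on $X^{(m-1)}$ is $\Gamma'$-invariant, and it is locally constant by induction. Let $\chi\ge0$ be a compactly supported Lipschitz function with $\sum_{\xi\in\Gamma'}\chi\circ\xi=1$. Then
\[
\int d\chi(F)=\sum_\xi\int(\chi\circ\xi)\,d\chi(F)=\sum_\xi\int\chi\,d(\chi\circ\xi^{-1})(F)=0.
\]
Near the support of $\chi$, the strata are unions of open cells of a finite complex $\E(S)$. The divergence theorem on these cells gives
\begin{equation}\label{eq:flux}
\int_{X^{(m)}}\chi(y)\,\Psi(y)\,dy=0.
\end{equation}
Here $\Psi(y)$ is the total flux of $F$ from $\Lambda_y$ into the half-spaces $H_p=\Lambda_y+[0,\infty)p$ which make up $X^{(m-1)}$ near $y$. The function $\Psi$ is locally constant and $\Gamma'$-invariant.

We can take each $p$ in a single factor $\T(C)$, with $\mu(p)=(1,1)$. The contribution of $H_p$ is then
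\[
c_p\,\omega(p)\int_{s>0,\ \|\lambda+sp\|\le R}s\,\bigl(f(\eps p,\lambda+sp)-f(\eps p,\lambda-sp)\bigr)\,d\lambda\,ds,
\]
where $\eps>0$ is small and $c_p>0$ depends only on the norm $(\lambda,s)\mapsto\|\lambda+sp\|$.

Suppose that $A(y)$ has several components of positive codimension and that $\omega(p)\ne0$. Then $C$ has codimension one. This is clear for $m=2$. For $m\ge3$ it holds because the complement of the apex in a product of two non-trivial cones is connected. As $\T(C)$ consists of at least three half-spaces, the integrand vanishes. So $\Psi(y)=0$.

If there is only one such component, then $\|\lambda+sp\|$ does not depend on $p$. Hence $\Psi(y)$ is a positive multiple of $\int s^2I(g_{\lambda,s})\,d\lambda\,ds\ge0$.

By \eqref{eq:flux}, $\Psi$ vanishes. Since $R$ is arbitrary and the integrands are continuous, $I(g_{\lambda,s})=0$ for all $\lambda$ and $s$. Proposition \ref{Prop:local}$(i)$ now gives equality in \eqref{eq:squeeze}, so $f$ is parallel near $y$.

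Finally, let $A$ be non-polar. A vector $v$ with $\mu(v)=(1,1)$ at a regular point of $\T(A)$ starts a straight ray with limit direction in $\Sigma$. By \eqref{eq:ray} and Proposition \ref{Prop:local}$(ii)$, each $g_{\lambda,s}$ has the same value on all these vectors. This is tameness at $y$.
\end{proof}

\section{Product Decomposition and Morse Isometries}

Since $X$ is contractible, Proposition \ref{Prop:rec} shows that the colours of $\F$ are globally defined. The group $\Gamma$ permutes them, and we let $\Gamma_0$ be the kernel of this action.

\begin{Lem}\label{Lem:product}
The space $X$ is an $l_\infty$-product with one factor for each block, and $\Gamma_0$ preserves the factors. The factor of a non-soft block is a Euclidean building.
\end{Lem}

\begin{proof}
By Lemma \ref{Lem:colour}$(ii)$, each block corresponds to a union of components of $A(y)$. This gives compatible local $l_\infty$-product decompositions. We globalize them by the usual de Rham argument, calling one block horizontal and the others vertical.

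A horizontal and a vertical rectifiable path starting at a point $o$ span a unique rectangle with horizontal and vertical coordinate curves. It is built from small squares. This is possible because the lengths of the coordinate curves are constant, so the rectangle stays in a compact ball, on which the product charts have uniform size. The opposite corner defines a local isometry to $X$ from the product of the universal covers of the two leaves through $o$. This product is a complete length space, so the map is a covering, hence an isometry. The factors are retracts, so they are injective. They are also proper, geodesically complete and of pure dimension.

In the factor of a non-soft block, all graphs $A(y)$ are polar by Lemma \ref{Lem:colour}$(iii)$. Give the cells the Euclidean metric. By Lemma \ref{Lem:polar}, the factor is then locally a cone over a spherical building. Being complete and simply connected, it is $\mathrm{CAT}(0)$. In dimension one it is a tree. In dimension $n\ge2$ we apply the theorem of Charney and Lytchak \cite{ChaL}: a piecewise Euclidean $\mathrm{CAT}(0)$ complex is a metric Euclidean building if every $(n-1)$-cell lies in at least two $n$-cells, the links of positive dimension are connected, and the one-dimensional links have diameter $\pi$.
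\end{proof}

Now let $Z$ be the factor of a soft block $\pm\kappa$, and write $\mu:=(m_\kappa,m_{-\kappa})$ on $\T Z$. If $\kappa\ne-\kappa$, the vector equal to $1$ on $\kappa$ and to $-1$ on $-\kappa$ lies in every $\Lambda_y$. It generates an isometric flow $\Phi$ commuting with $\Gamma_0$. The curve $t\mapsto\Phi_{a+bt}\gamma(t)$ is straight whenever $\gamma$ is, and in particular $d(x,\Phi_sx)=|s|$. If $\kappa=-\kappa$, we let $\Phi$ be trivial.

A \textit{broken path} is a concatenation of finitely many segments of straight lines. Its \textit{defect} is the sum, over the break points, of the distances between the forward velocities of the two lines.

\begin{Lem}\label{Lem:chain}
Let $\gamma_1,\gamma_2$ be straight segments in $Z$ with $\mu(\gamma_1^+)=\mu(\gamma_2^+)$, and let $\eps>0$. There are $g\in\Gamma_0$, a broken path $b\colon[0,T]\to Z$ which begins with $\gamma_1$ and afterwards ends with $g\gamma_2$, and a straight segment $c$ with
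\[
d(b(t),c(t))\le\eps\min\{t,T-t\}\qquad\text{for all }t\in[0,T].
\]
\end{Lem}

\begin{proof}
Let $f(w)$ be the infimum of the defects of broken paths which begin with $\gamma_1$ and end with forward velocity in $\Gamma_0w$; segments of duration zero are allowed. This function is monotone and $\Gamma_0$-invariant, so its pullback to $X$ lies in $\F$. Since the block is soft, $f$ depends only on $\mu$. Hence $f$ vanishes at the initial velocity of $\gamma_2$, which gives $g$ and a path $b$ of defect at most $\eps$.

Let $c$ be the straight segment with the same endpoints, and put $D(t):=d(b(t),c(t))$. This function is convex between the break points. At a break point, its derivative drops by at most the defect there, since $D$ would remain convex if $b$ went on along the previous line. As $D(0)=D(T)=0$, we get $|D'|\le\eps$.
\end{proof}

\begin{Lem}\label{Lem:line}
There are a straight line $\gamma$ in $Z$ with $\mu(\gamma^+)=(1,1)$ and $r>0$ such that every straight line $\tilde\gamma$ with $d(\gamma(t),\tilde\gamma(t))\le r$ for all $t$ has the form $\Phi_b\gamma(\cdot+a)$.
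\end{Lem}

\begin{proof}
Take a regular chart, with coordinates of colour $\kappa$. If $\kappa=-\kappa$, put
\[
v:=(1,0,\dots,0),\qquad w:=(1,1,\dots,1),
\]
and call the first coordinate \textit{leading}. Otherwise put
\[
v:=(1,-1,0,\dots,0),\qquad w:=(1,-1,1,\dots,1),
\]
and call the first two coordinates leading. Lemma \ref{Lem:chain} gives a straight line $\gamma$ with velocities close to $v$ and to $gw$ at regular points $\gamma(t_1)$ and $\gamma(t_2)$. After a small change of speed and of the component along $\Phi$, we have $\mu(\gamma^+)=(1,1)$.

Let $\tilde\gamma$ be as in the statement, with $r$ small. Near $t_1$ and $t_2$ it is linear in these charts, with velocities close to those of $\gamma$. After a shift of order $r$ in time and along $\Phi$, the leading coordinates of $z:=\tilde\gamma(t_1)-\gamma(t_1)$ vanish.

The function $d(\gamma(t),\tilde\gamma(t+a))$ is bounded and convex in $t$, so it depends only on $a$. Suppose that $z\neq0$ and consider its right derivative at $a=0$. Computed at $t_1$, this is up to sign a non-leading coordinate of $\tilde\gamma^+(t_1)$, so its modulus is less than $1/2$. Computed at $t_2$, it is up to sign a coordinate of $\tilde\gamma^+(t_2)$, so its modulus exceeds $1/2$. Hence $z=0$, and the shifted line equals $\gamma$.
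\end{proof}

The last step adapts Ballmann's closing argument \cite[Section~III.3]{Bal}.

\begin{Prop}\label{Prop:morse}
Some element of $\Gamma_0$ acts on $\bar Z:=Z/\Phi$ as a Morse isometry.
\end{Prop}

\begin{proof}
The space $\bar Z$ is proper and geodesic. The distance between the projections of two straight curves is convex, because $\Phi_{a+bt}$ preserves straightness. So any two points $z,z'\in\bar Z$ are joined by a unique projected straight segment $[z,z']$. We denote the projection of the line from Lemma \ref{Lem:line} again by $\gamma$; it has unit speed. Put $o:=\gamma(0)$ and rescale so that $r=3$.

There is $\ell\ge10$ such that every segment with endpoints within $3$ of $\gamma(-\ell)$ and $\gamma(\ell)$ passes within $1/10$ of $o$. Otherwise, lifts of counterexamples would subconverge to a line contradicting Lemma \ref{Lem:line}.

If $d(o,z)\ge2\ell$, let $z_*$ be the point of $[o,z]$ at distance $2\ell$ from $o$. By convexity,
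\begin{equation}\label{eq:star}
d(z_*,z'_*)\le4\ell\,d(z,z')/d(o,z).
\end{equation}
Let $O_\pm$ be the set of these $z$ with $d(z_*,\gamma(\pm2\ell))\le1$. We claim that
\begin{equation}\label{eq:gate}
d(o,[z,z'])\le1/10\qquad\text{for all }z\in O_-,\ z'\in O_+.
\end{equation}
Suppose first that $[z,z']$ contains a point $o'$ with $d(o,o')\le1$. Then its two points at distance $\ell$ from $o'$ lie within $3$ of $\gamma(\pm\ell)$, and \eqref{eq:gate} follows from the choice of $\ell$. Such a point $o'$ exists for the pair $z_*,z'_*$. Moving this pair radially to $z,z'$ proves the claim by continuity.

Apply Lemma \ref{Lem:chain} to $\gamma|_{[0,2\ell]}$ and $\gamma|_{[-2\ell,0]}$. We obtain $g\in\Gamma_0$ with $D:=d(o,go)\ge3\ell$ such that $(g^{\pm1}o)_*$ lies within $1/10$ of $\gamma(\pm2\ell)$. Let $z\in gO_+$. Since $o\in gO_-$, the segment $[o,z]$ passes within $1/10$ of $go$. Hence
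\[
d(o,z)\ge D+d(go,z)-1/5\quad\text{and}\quad d(z_*,\gamma(2\ell))\le3/10.
\]
By \eqref{eq:star}, the ball of radius $d(o,z)/(10\ell)$ about $z$ lies in $O_+$. In particular the sets $g^kO_+$ are nested, and $d(o,g^ko)\ge k(D-1/5)$ for $k\ge0$.

It follows that $P(z):=\max\{k:z\in g^kO_+\}$ is well defined and bounded on bounded sets, with $P(gz)=P(z)+1$. Moreover $|P(z)-P(z')|\le1$ if $z$ and $z'$ have distance at least $R$ from the orbit $\gen go$ and $d(z,z')\le R/(10\ell)$.

Consider a quasi-geodesic with endpoints on this orbit. We may assume that it is a path whose subpaths from $z$ to $z'$ have length at most $Kd(z,z')+K$. Take an excursion of length $\lambda$ outside the $R$-neighbourhood of the orbit, with endpoints at distance $R$ from $g^jo$ and $g^{j'}o$. With a constant $C(R)$ we have
\[
|j-j'|\le C(R)+10\ell\lambda/R\quad\text{and}\quad\lambda\le K(2R+D|j-j'|)+K.
\]
For $R=20KD\ell$, these inequalities bound $\lambda$. Thus $g$ is Morse.
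\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Lemma \ref{Lem:product} gives the decomposition, and $(i)$ holds for the non-soft blocks. For a soft block, Proposition \ref{Prop:morse} gives $(ii)$ if $\kappa=-\kappa$ and $(iii)$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:acyl}]
The space $X$ itself satisfies $(ii)$ or $(iii)$. By \cite{SisZ}, a group acting geometrically on an injective space with a Morse ray is acylindrically hyperbolic or virtually cyclic. This covers $(ii)$.

In case $(iii)$, fix $x\in X$ and choose $g_k\in\Gamma_0$ so that the points $g_k\Phi_kx$ stay bounded. For each $s$ in a finite generating set of $\Gamma_0$, the elements $g_ksg_k^{-1}$ move these points by $d(x,sx)$, so they range over a finite set. Hence infinitely many elements $g_j^{-1}g_k$ are central in $\Gamma_0$.
\end{proof}

\end{document}
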